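\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cory}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{eg}{Example}
\newcommand\bbz{\mathbb Z}
\newcommand\bbf{\mathbb F}
\newcommand\SL{\mathrm{SL}}
\newcommand\Fr{^{\mathrm F}}
\newcommand\cQ{\mathcal Q}
\newcommand\cO{\mathcal O}
\newcommand\cV{\mathcal V}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\RHom{RHom}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\RInd{RInd}
\DeclareMathOperator\tp{top}

\begin{document}
\title{Tilting characters for $\SL_3$ and the decomposition\\ numbers for three-part partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose $p\geq5$ is prime. The composition factors in characteristic $p$ of the Specht modules labelled by three-part partitions are governed by the characters of the tilting modules for $\SL_3$, and the difficult characters are those with highest weight near a wall of the dominant chamber. We prove a formula for all of these in terms of the cohomology of line bundles whose weights are smaller by a factor of about $p$. We evaluate the formula in closed form throughout the lowest $p^3$-alcove, which is the setting of the billiards conjecture of Lusztig and Williamson. This gives every three-part decomposition number of $\mathfrak S_n$ for $n\leq p^3$.

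We also prove that, for every $n$, the three-part decomposition numbers in a block of weight $w$ are at most $w^{O(\log w)}$, uniformly in $p$. So the exponential growth predicted by Lusztig and Williamson does not occur.
\end{abstract}

\section{Introduction}

This paper concerns the central problem in the modular representation theory of the symmetric group, which is to find the composition multiplicities $[S^\lambda:D^\mu]$ of the Specht modules. Much work has gone into making these modules accessible to calculation. For example, Fayers \cite{F} simplified the homogeneous Garnir relations for graded Specht modules, using Dyck tilings to analyse the permutation module for a two-part composition. For decomposition numbers, two parts is also where complete formulae stop. James \cite{Ja} solved that case fifty years ago, and the case of three parts has remained open.

By work of Donkin \cite{D} and Erdmann \cite{E}, the three-part problem is equivalent to finding the characters of the indecomposable tilting modules for $\SL_3$. Standard reductions leave one sequence of modules $T_1,T_2,\dots$, whose highest weights run along a wall of the dominant chamber. Their characters have been determined for highest weights of size up to a small multiple of $p^2$. Beyond that, Lusztig and Williamson \cite{LW} used computer calculations to formulate the \emph{billiards conjecture}. It describes the characters up to size about $p^3$ by a discrete dynamical system, and it predicts that three-part decomposition numbers grow exponentially with the weight of the block.

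We prove three results, for every $p\geq5$. The first (Theorem \ref{main}) is a formula for the character of every $T_m$. It consists of at most three Weyl characters, together with correction terms read off from the minimal tilting complexes of certain line bundle cohomologies. The second (Theorem \ref{zval}) evaluates the correction terms as explicit sums of Weyl characters for $m\leq2p^2$, and so gives all three-part decomposition numbers for $n\leq p^3$. The third (Theorem \ref{growth}) is a quasi-polynomial bound for all tilting characters of $\SL_3$, which disproves the prediction of exponential growth. We do not obtain a closed form for the correction terms beyond $p^3$.

The idea is that, modulo modules projective for the Frobenius kernel, $T_m$ is just a line bundle on the minimal nilpotent orbit. This line bundle has a doubly infinite resolution by tilting modules, and we recover $T_m$ by cutting the resolution in the middle.

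The paper is arranged as follows. Section \ref{defs} fixes notation. In Section \ref{geom} we use a theorem of Achar and Riche to construct the resolutions, and in Section \ref{wall} we prove the character formula and the bound. In Section \ref{eval} we evaluate the formula, and then compare our results with earlier work. Section \ref{sym} returns to the symmetric group.

\section{Definitions}\label{defs}

\subsection{Weights and line bundles}

Throughout, $\bbf$ is an algebraically closed field of characteristic $p\geq5$ and $G=\SL_3(\bbf)$. We write $B$ for the negative Borel subgroup, $G_1$ for the Frobenius kernel and $V\Fr$ for the Frobenius twist of a module, complex or character $V$. We work in the bounded derived category $D(G)$ of finite-dimensional $G$-modules. The character $\ch Y$ of a complex is the alternating sum of the characters of its terms. We say that $Y$ is \emph{built from} $Y_1,\dots,Y_s$ if it is an iterated extension of these objects, each used once and without shifts.

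Weights are written in the basis of fundamental weights, so the simple roots are $\alpha_1=(2,-1)$ and $\alpha_2=(-1,2)$, and $\rho=(1,1)$. \emph{Our labels for $G$-modules are shifted by $\rho$.} Call $\xi=(x,y)$ \emph{positive} if $x,y>0$. In this case $L(\xi)$, $\Delta(\xi)$, $\nabla(\xi)$ and $T(\xi)$ are the simple, Weyl, induced and indecomposable tilting modules of highest weight $\xi-\rho$. For any $\xi=(x,y)\in\bbz^2$, set
\[
H(\xi)=\RInd_B^G(\xi-\rho),\qquad \chi(\xi)=\ch H(\xi),\qquad|\xi|=\max\{|x|,|y|,|x+y|\}.
\]
Let $W$ be the Weyl group, and $W_p$ the group generated by the reflections in the lines on which one of $x,y,x+y$ is a multiple of $p$. These lines cut the plane into \emph{facets}, namely alcoves, walls and vertices. The \emph{upper} side of a wall is the side on which the relevant one of $x,y,x+y$ is larger.

We use the following standard facts \cite[II.3--II.7]{J}.
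\begin{itemize}
\item[(H1)] $H(x,y)=0$ if $xy=0$. If $(x,y)$ is positive, then $H(x,y)\cong\nabla(x,y)$ and $H(-y,-x)\cong\Delta(x,y)[-3]$.
\item[(H2)] If $x=a$ or $x=ap$ with $1\leq a\leq p$, then $H(x,y)\cong H(-x,x+y)[1]$, and symmetrically for $y$. If $|\xi|\leq p$, then Bott's theorem holds: $H(\xi)\cong L(\eta)[-\ell(w)]\cong T(\eta)[-\ell(w)]$ if $\xi=w\eta$ with $w\in W$ and $\eta$ positive, and $H(\xi)=0$ if there is no such $\eta$.
\item[(H3)] If $\eta$ is positive and $w\in W$, then $L(\eta)$ occurs exactly once in the cohomology of $H(w\eta)$, in degree $\ell(w)$, and all other composition factors have lower highest weight.
\item[(H4)] Suppose $\eta$ lies in the closure of the facet of $\xi$. Translation takes $H(\xi)$ to $H(\eta)$. The opposite translation takes $H(\eta)$ to an object built from the $H(\xi')$, lower weights first, where $\xi'$ runs over the orbit of $\xi$ under the stabiliser of $\eta$ in $W_p$.
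\item[(H5)] $H(p\xi)\cong L(p\rho)\otimes H(\xi)\Fr$.
\end{itemize}
We write $\tau_\xi$ for the effect on characters of the second translation in (H4). That is, $\tau_\xi\chi(\eta)$ is the sum of the $\chi(\xi')$ over those $\xi'\in W_p\xi$ whose facet has $\eta$ in its closure.

\subsection{Tilting modules}

Let $\mathcal B$ be the sum of blocks whose simple modules $L(\xi)$ have $\xi\equiv(1,0)$, $(-1,1)$ or $(0,-1)$ modulo $p$. The positive weights of this kind with a coordinate less than $p$ are the weights $\kappa_m$ for $m\in\bbz$, where for $u\geq1$
\[
\kappa_{2u}=(pu,p-1),\quad\kappa_{2u-1}=(pu-1,1),\quad\kappa_{2-2u}=(1,pu),\quad\kappa_{1-2u}=(p-1,pu+1).
\]
Put $T_m=T(\kappa_m)$. Translation within a facet is an equivalence, and translation off a wall takes $T(\eta)$ to $T(\xi)$, where $\xi$ lies in the alcove on the upper side \cite[E.11]{J}. Together with Donkin's tensor product formula \cite[E.9]{J} and the known characters of the projective $G_1$-modules \cite{Hu}, this reduces all tilting characters to the $\ch T_m$ for $m\geq1$, as follows.
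\begin{itemize}
\item[(T1)] Suppose $\eta$ is positive and $0\leq a,b<p$. Then $T(p\eta+(a,b))\cong T(p+a,p+b)\otimes T(\eta)\Fr$. Its character is obtained from $\ch T(\eta)$ by replacing each $\chi(\zeta)$ with $\sum_\gamma\chi(p\zeta+\gamma)$. Here $\gamma$ runs over the orbit $W(a,b)$, and also over $W(p-b,p-a)$ if $a+b>p$.
\item[(T2)] Suppose $\xi=(x,y)$ is positive with $y<p$, and let $m=\lfloor x/p\rfloor+\lfloor(x+y)/p\rfloor$. Then $\ch T(\xi)$ equals $\chi(\xi)$ if $m=0$, and $\tau_\xi\ch T_m$ otherwise. The case $x<p$ follows by interchanging the coordinates.
\end{itemize}

The restricted simple modules in $\mathcal B$ are
\[
L_0=L(1,p),\qquad L_1=L(p-1,1),\qquad L_2=L(p,p-1),
\]
and each is a Weyl module. Their injective hulls over $G_1$ are the tilting modules
\[
Q_0=T(p,2p-1),\qquad Q_1=T(2p-1,p+1),\qquad Q_2=T(p+1,p).
\]
Let $\cQ$ be the category of direct sums of the modules $Q_i\otimes T(\eta)\Fr$. These modules and the $T_m$ are all the indecomposable tilting modules in $\mathcal B$.

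Write $\chi^+(\xi)=\chi(\xi)$ if $\xi$ is positive, and $\chi^+(\xi)=0$ otherwise. For $u,v\in\bbz$ define
\[
e(u,v)=\chi^+(pu+1,pv),\qquad f(u,v)=\chi^+(pu-1,pv+1),\qquad g(u,v)=\chi^+(pu,pv-1),
\]
and
\begin{align*}
q_0(u,v)&=e(u-1,v)+f(u+1,v-1)+g(u,v+1),\\
q_1(u,v)&=e(u,v-1)+e(u-1,v+1)+f(u+1,v)+f(u,v-1)+g(u+1,v)+g(u-1,v+1),\\
q_2(u,v)&=e(u,v)+f(u,v)+g(u,v).
\end{align*}
By (T1), $\ch Q_i\cdot\chi(u,v)\Fr=q_i(u,v)$ when $u,v\geq1$. If $u<0$ or $v<0$, then $q_i(u,v)=0$. We use the remaining values to define
\begin{equation}\label{tm}
t_m=\sum q_i(u,v),\qquad\text{summing over all $i,u,v$ with }\min\{u,v\}=0,\quad2(u-v)+i=m.
\end{equation}
Explicitly, for $u\geq1$ we have
\begin{align*}
t_{2u}&=g(u,1)+f(u-1,0),&t_{2u-1}&=f(u,0)+e(u-2,1)+g(u-2,1),\\
t_{2-2u}&=e(0,u)+f(1,u-2),&t_{1-2u}&=f(1,u)+g(1,u)+e(0,u-1).
\end{align*}

\subsection{Minimal complexes}

The category $D(G)$ is the bounded homotopy category of tilting modules. So each $Y\in D(G)$ is represented by a \emph{minimal complex} $C^\bullet(Y)$ of tilting modules, unique up to isomorphism, in which no component of the differential between indecomposable summands is invertible. When we speak of the \emph{terms} or \emph{degrees} of $Y$, we mean those of $C^\bullet(Y)$, and $\tp Y$ denotes the largest such degree. If $Y$ is built from $Y_1,\dots,Y_s$, then its terms are obtained from those of $\bigoplus Y_j$ by cancelling some pairs of isomorphic summands in adjacent degrees. Translation functors preserve tilting modules, so they do not increase $\tp$.

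\begin{lemma}\label{range}
Suppose $\xi=(x,y)\in\bbz^2$.
\begin{enumerate}
\item $C^n(H(x,y))\cong C^{3-n}(H(-y,-x))$ for all $n$.
\item If $\xi^-,\xi^+$ are mirror images lying in the alcoves on the lower and upper sides of a wall, then $\tp H(\xi^+)\leq\tp H(\xi^-)\leq\tp H(\xi^+)+1$.
\item $\tp H(\xi)\leq\sum\lceil-a/p\rceil$, summing over the negative members $a$ of the list $x,y,x+y$. Hence the degrees of $H(\xi)$ lie between $-2|\xi|/p$ and $3+2|\xi|/p$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Serre duality the contravariant dual of $H(x,y)$ is $H(-y,-x)[3]$. Tilting modules are self-dual, so (1) follows. For (2), (H4) gives a triangle $H(\xi^-)\to Z\to H(\xi^+)$ in which $Z$ is the image of either end under a wall-crossing functor. So $\tp Z\leq\tp H(\xi^\pm)$, and both inequalities follow. For (3), apply (2) along a shortest gallery from the lowest alcove to the alcove containing $\xi+\epsilon\rho$ for small $\epsilon>0$, and then translate to $\xi$. The given sum counts the downward crossings. The last statement follows using (1).
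\end{proof}

Our correction terms are the following characters, defined for $x\in\bbz$ and $r\geq0$:
\[
z(x,r)=\sum_{n\geq0}(-1)^n\ch C^{r+2+n}\big(H(-x-r,x)\big).
\]

\begin{lemma}\label{small}
Suppose $r\geq0$, and either $-r\leq x\leq0$ or $|2x+r|\leq2p-2$. Then $\tp H(-x-r,x)<r+2$, so $z(x,r)=0$. If moreover $r=0$, then $H(-x,x)=0$.
\end{lemma}

\begin{proof}
If $r\leq1$, use Bott's theorem. If $r\geq2$, then the sum in Lemma \ref{range}(3) is at most $2\lceil r/p\rceil+1\leq r+1$.
\end{proof}

\section{The cotangent bundle of the projective plane}\label{geom}

In this section we attach to each $m\in\bbz$ a doubly infinite tower of objects in $D(G)$, whose successive cones have terms in $\cQ$.

\subsection{The Achar--Riche functor}

Let $P\supset B$ be the parabolic subgroup with Levi root $\alpha_2$, and $\mathfrak n$ the Lie algebra of its unipotent radical, which has weights $-\alpha_1$ and $-\rho$. Let $\mathcal X=G\times^P\mathfrak n=T^*\mathbb P^2$, with the $\mathbb G_m$-action for which linear functions on $\mathfrak n$ have degree $2$. Let $\mathcal D$ be the bounded derived category of $G\times\mathbb G_m$-equivariant coherent sheaves on $\mathcal X$, and let $\{1\}$ be the shift which raises internal degrees by $1$. For $\xi\in\bbz^2$, let $\cV(\xi)\in\mathcal D$ be the (shifted) vector bundle associated with $\RInd_B^P(\xi-\rho)$, generated in internal degree $0$.

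\begin{thm}[Achar and Riche \cite{AR}]\label{ar}
There is a triangulated functor $\Phi:\mathcal D\to D^b(\mathcal B)$ with the following properties.
\begin{enumerate}
\item $\Phi\circ\{1\}\cong\Phi[-1]$, and $\Phi$ induces isomorphisms $\bigoplus_d\Hom(F,F'\{d\}[d])\cong\Hom(\Phi F,\Phi F')$.
\item $\Phi(F\otimes V)\cong\Phi F\otimes V\Fr$ for $V\in D(G)$.
\item $\Phi\cV(x,y)\cong H(px-p+1,py)$.
\end{enumerate}
\end{thm}

Here $\Phi$ is the composite of the Koszul duality, formality and induction functors of \cite{AR} for $P$, which require $p$ to exceed the Coxeter number $3$. Each of these commutes with tensoring by complexes of modules for the Frobenius twist of $G$, which we identify with $G$. We normalise $\Phi$ so that the bundle associated with a $P$-module $V$ goes to $\RInd_P^G(\Ind_B^P(0,p-1)\otimes V\Fr)$. Then (3) follows from the analogue of (H5) for $P$.

For $i=0,1,2$ let $\cO_i=\cV(1-i,1)\{-i\}$, a shift of the pullback of $\cO_{\mathbb P^2}(-i)$. By (H1) and (H2), $\Phi\cO_i\cong L_i$. We have
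\[
\RHom_{\mathcal X}(\cO_i,\cO_{i'})=\bigoplus_{j\geq0}H(i-i'+j+1,\,j+1)\{i-i'+2j\},
\]
and this has no higher cohomology. By Beilinson's theorem $\cO_0\oplus\cO_1\oplus\cO_2$ is therefore a tilting bundle. Its endomorphism algebra $A$ is non-negatively graded, with $A_0=\bbf^3$. We use the resulting equivalence to identify $\mathcal D$ with the bounded derived category of finitely generated graded $G$-equivariant right $A$-modules.

An object $F\in\mathcal D$ now has \emph{components} $F_{i,d}=\RHom_{\mathcal X}(\cO_i,F)_d\in D(G)$, and truncations $F_{\geq d}$ by internal degree. Let $S_i$ be the one-dimensional $A$-module with $(S_i)_{i,0}=\bbf$. It is supported on the zero section of $\mathcal X$, and there are triangles
\begin{equation}\label{trunc}
F_{\geq d+1}\longrightarrow F_{\geq d}\longrightarrow\bigoplus_iS_i\otimes F_{i,d}\{d\}.
\end{equation}
Let $\Gamma_i$ be the functor $\RHom_{G_1}(L_i,-)$ with the Frobenius twist removed; it is right adjoint to $V\mapsto L_i\otimes V\Fr$. For $V\in D(G)$, Theorem \ref{ar} gives an isomorphism, natural in $F$,
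\begin{equation}\label{adj}
\Hom(V,\Gamma_i\Phi F)\cong\bigoplus_d\Hom(V,F_{i,d}[-d]).
\end{equation}

\begin{lemma}\label{simple}
$\Phi S_i\cong Q_i$ for $i=0,1,2$.
\end{lemma}

\begin{proof}
Let $V$ in \eqref{adj} run over the shifts of Weyl modules. We find that $\Gamma_{i'}\Phi S_i$ is $\bbf$ if $i'=i$, and zero otherwise. The same holds for $\Gamma_{i'}Q_i$. The composition factors of $Q_i$ have the form $L_{i'}\otimes L(\eta)\Fr$ with $|\eta|\leq4<p$, so \eqref{adj} gives $\Hom(Q_i/L_i,\Phi S_i[1])=0$. Hence a non-zero morphism $L_i\to\Phi S_i$ extends to $Q_i$. The cone of the extension is killed by every $\Gamma_{i'}$. A non-zero object of $D^b(\mathcal B)$ cannot have this property, as one sees from the socle of its lowest cohomology.
\end{proof}

\subsection{The towers}

Let $\pi:\hat{\mathcal X}=G\times^B\mathfrak g_{-\rho}\to\mathcal X$ be the blow-up of the zero section, and let $U$ be the complement of the zero section in either space. For $\xi=(x,y)$ define
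\[
J(\xi)=R\pi_*\,\cO_{\hat{\mathcal X}}(\xi-\rho)\{x+y\}.
\]
The ideal of the exceptional divisor is $\cO_{\hat{\mathcal X}}(\rho)\{2\}$, so there are morphisms $J(\xi+\rho)\to J(\xi)$ which are isomorphisms over $U$. The components of $J(\xi)$ are
\begin{equation}\label{comp}
J(\xi)_{i,\,x+y+i+2j}=H(x+i+j,\,y+j)\qquad(j\geq0),
\end{equation}
and all others vanish. So for fixed $m=y-x$ and $d$, the truncation $J(\xi)_{\geq d}$ is independent of $\xi$ once $x+y\leq d-2$. For such $\xi$ we put
\[
X_m^d=\Phi\big(J(\xi)_{\geq d}\big)[2].
\]
By \eqref{trunc} and Lemma \ref{simple} there are triangles
\[
X_m^{d+1}\longrightarrow X_m^d\longrightarrow Y_m^d,\qquad Y_m^d=\bigoplus_iQ_i\otimes H\left(\tfrac{d-m+i}2,\tfrac{d+m-i}2\right)\Fr[2-d],
\]
where $i\in\{0,1,2\}$ satisfies $i\equiv d+m\pmod2$. Note that the terms of $Y_m^d$ lie in $\cQ$.

\begin{lemma}\label{nocancel}
Suppose $a<b$. Then the terms of the cone of $X_m^b\to X_m^a$ are those of $Y_m^a\oplus\dots\oplus Y_m^{b-1}$, with no cancellation.
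\end{lemma}

\begin{proof}
On complexes with terms in $\cQ$ the functor $\Gamma_i$ is computed termwise. It sends $Q_i\otimes T(\eta)\Fr$ to $T(\eta)$, and kills $Q_{i'}\otimes T(\eta)\Fr$ for $i'\neq i$. It takes nilpotent endomorphisms to nilpotent endomorphisms, and so it preserves minimal complexes. It therefore suffices to show that each $\Gamma_iX_m^d\to\Gamma_iY_m^d$ is a split epimorphism. By \eqref{adj} this morphism is surjective on $\Hom(V,-)$ for every $V\in D(G)$, and we may take $V=\Gamma_iY_m^d$.
\end{proof}

\begin{propn}\label{limits}
Suppose $K$ has terms in $\cQ$, and $m,m',d'\in\bbz$. Then
\[
\varinjlim_{d\to\infty}\Hom(X_m^d,K)=0,\qquad\varinjlim_{d\to-\infty}\Hom(K,X_m^d)=0,\qquad\varinjlim_{d\to-\infty}\Hom(X_{m'}^{d'},X_m^d[n])=0\quad(n>0).
\]
\end{propn}

\begin{proof}
We may assume $K=\Phi(S_i\otimes V)$, and by Theorem \ref{ar}(1) we may treat one internal degree at a time. The first limit vanishes because there are no non-zero morphisms in $\mathcal D$ from an object in internal degrees $\geq d$ to one in internal degrees $<d$.

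For the other two we may replace the tower with the cofinal system $J(\xi-j\rho)$. Since $U$ is the complement of a Cartier divisor in $\hat{\mathcal X}$, and cohomology commutes with direct limits, we have
\[
\varinjlim_j\Hom\big(F,J(\xi-j\rho)\big)=\Hom\big(F|_U,J(\xi)|_U\big)\qquad\text{for }F\in\mathcal D.
\]
This vanishes when $F$ is supported on the zero section, which deals with the second limit.

Now $U$ is a $\mathbb G_m$-bundle over $G/B$, with algebra of functions $\bigoplus_{j\in\bbz}\cO(j\rho)\{2j\}$. So for any $\xi'$, the equivariant group $\operatorname{Ext}^s(J(\xi')|_U,J(\xi)|_U)$ in internal degree $h$ is either zero or $H^s(B,\nu)$, for a weight $\nu=(a,b)$ with $a+b=h$. This group contributes to the third limit for $n=s+h$. But $a+b$ is the height of $\nu$, so $H^s(B,\nu)=0$ unless $s\leq-h$ \cite[II.4.10]{J}.
\end{proof}

\begin{propn}\label{lead}
Suppose $m\in\bbz$. Then $\ch X_m^1=t_m$. For every $d$, the module $T_m$ occurs exactly once among the terms of $X_m^d$, in degree $0$. Every other indecomposable term either lies in $\cQ$ or is a module $T_{m'}$ for which $\kappa_{m'}$ has smaller Euclidean length than $\kappa_m$.
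\end{propn}

\begin{proof}
Take $\xi=(x,y)$ with $y-x=m$, and put $h=x+y$ and $Z=\Phi J(\xi)[2]$. The terms of $Z$ outside $\cQ$ are the same as those of each $X_m^d$. Now $\hat{\mathcal X}$ is the divisor in $G\times^B\mathfrak n$ cut out by a function of weight $\alpha_1$. So there is a triangle $\cV(\xi+\alpha_1)\{h+2\}\to\cV(\xi)\{h\}\to J(\xi)$, and $Z$ is built from
\[
H(\xi_1)[2-h]\quad\text{and}\quad H(\xi_2)[1-h],\qquad\text{where }\xi_1=(px-p+1,py),\quad\xi_2=\xi_1+p\alpha_1.
\]
The squared length of $\xi_2$ exceeds that of $\xi_1$ by $2p(px+1)$. For $u\geq1$ we choose $\xi$ as follows.
\[
\begin{array}{c|c|c|l|c}
m&\xi&h&\text{weight of the form }w\kappa_m&\ell(w)\\\hline
2u&(-u,u)&0&\xi_1=(1-p-pu,\,pu)&2\\
2u-1&(1-u,u)&1&\xi_1=(1-pu,\,pu)&1\\
2-2u&(u-1,1-u)&0&\xi_2=(pu+1,\,-pu)&1\\
1-2u&(u-1,-u)&-1&\xi_2=(pu+1,\,-pu-p)&2
\end{array}
\]
In each row the other weight either has a zero coordinate, or is $W$-conjugate to a positive weight and is shorter. By (H1) and (H3), $L(\kappa_m)$ occurs once in the cohomology of $Z$, in degree $0$, and every other composition factor has a shorter label. The statement about terms follows.

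For the character, note that $\ch Y_m^0=0$ and $\ch Z=(-1)^h(\chi(\xi_1)-\chi(\xi_2))$. We compare $Z$ with $X_m^1$ using \eqref{comp}. In the first and third rows $\ch X_m^1=\ch Z=t_m$, and the same holds in the second row for $u\leq2$ and in the fourth for $u=1$. In the remaining cases of the second row, $Z$ lacks the component with $(i,d)=(2,1)$, and
\[
\ch X_m^1=f(u,0)-f(u-2,1)+q_2(u-2,1)=t_m.
\]
In the remaining cases of the fourth row, $Z$ has the extra component with $(i,d)=(0,-1)$, and
\[
\ch X_m^1=f(1,u)-f(2,u-2)+q_0(1,u-1)=t_m.\qedhere
\]
\end{proof}

\section{Tilting modules along the wall}\label{wall}

\subsection{The character formula}

Set $c_0=1$, and $c_r=2$ for $r>0$. Our first main result is the following.

\begin{thm}\label{main}
Suppose $m\in\bbz$. Then
\[
\ch T_m=t_m+\sum_{i=0}^2\ \sum_{\substack{x\in\bbz,\ r\geq0\\2x+r=m-i}}c_r\,\ch Q_i\cdot z(x,r)\Fr,
\]
and only finitely many summands are non-zero.
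\end{thm}

\begin{proof}
Choose an integer $D\geq|m|/2+8$. If $|d|\geq D$, then the weights $\xi$ appearing in $Y_m^d$ satisfy $|\xi|\leq3|d|/2$. So by Lemma \ref{range}(3), $Y_m^d$ lies in degrees $\geq1$ for $d\geq D$, and in degrees $\leq-2$ for $d\leq-D$. For $T\in\cQ$ and $n\geq0$ it follows that the maps $\Hom(X_m^d,T[n])\to\Hom(X_m^{d+1},T[n])$ are injective for $d\geq D$, and the maps $\Hom(T,X_m^d[n])\to\Hom(T,X_m^{d-1}[n])$ are injective for $d\leq-D$. Proposition \ref{limits} now gives
\begin{equation}\label{ends}
\Hom(X_m^D,T[n])=0=\Hom(T,X_m^{-D}[n])\qquad(T\in\cQ,\ n\geq0).
\end{equation}

Let $K$ be the minimal complex of the cone of $X_m^D\to X_m^{-D}$. Let $K'$ be the subcomplex formed by the terms in degrees $\geq0$, and $K''=K/K'$. The octahedral axiom gives an object $M_m$ with triangles
\begin{equation}\label{mm}
X_m^D\longrightarrow M_m\longrightarrow K',\qquad K''[-1]\longrightarrow M_m\longrightarrow X_m^{-D},
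\end{equation}
in which the composite $K''[-1]\to K'$ is, up to sign, the differential $K^{-1}\to K^0$. We shall prove that $M_m\cong T_m$. From \eqref{ends} and \eqref{mm} we have
\begin{equation}\label{orth}
\Hom(M_m,T[n])=0=\Hom(T,M_m[n])\qquad(T\in\cQ,\ n>0).
\end{equation}

\emph{Claim 1. $\Hom(M_{m'},M_m[n])=0$ for all $m'\in\bbz$ and $n>0$.}

Take a morphism $M_{m'}\to M_m[n]$. By Proposition \ref{limits} and the first triangle for $M_{m'}$, its composite with $M_m[n]\to X_m^d[n]$ vanishes for some $d\leq-D$. So it factors through $E[n-1]$, where $E$ is the cone of $M_m\to X_m^d$. But $E$ is built from $K''$ and $Y_m^d,\dots,Y_m^{-D-1}$, so it has terms in $\cQ$ and degrees $\leq-1$. Hence $\Hom(M_{m'},E[n-1])=0$ by \eqref{orth}.

\emph{Claim 2. $M_m$ is the direct sum of $T_m$ and a module in $\cQ$.}

We use induction on the Euclidean length of $\kappa_m$. The description of terms in Proposition \ref{lead} applies to $M_m$. So by \eqref{orth}, Claim 1 and induction, each indecomposable term $T\not\cong T_m$ satisfies $\Hom(T,M_m[n])=0=\Hom(M_m,T[n])$ for $n>0$. In a minimal complex, the inclusion of the last term and the projection onto the first term are not null-homotopic. So $M_m$ has no terms in non-zero degrees, and is a tilting module with $T_m$ as a summand. The sum of the terms outside $\cQ$ can now be read from the character. Indeed, $\ch M_m-t_m$ is a linear combination of characters of modules in $\cQ$, and by induction the same is true of $\ch T_{m'}-t_{m'}$ for each other term $T_{m'}$. To exclude such a term $T_{m'}$, we use the grading, as follows.

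The proof of Proposition \ref{limits} identifies morphisms from $X_{m'}^{d'}$ to $X_m^d$, in the quotient of $D^b(\mathcal B)$ by the complexes with terms in $\cQ$, with the sum of the groups $H^s(B,\nu)$ in internal degrees $h=-s$. (These morphisms are computed by the third direct limit there, because the second one vanishes.) The identification comes from restriction to $U$, so internal degrees add under composition. All the degrees $h$ are $\leq0$, and $h=0$ forces $s=0$, $\nu=0$ and $m'=m$. So for $m'\neq m$ the identity of $X_{m'}^{d'}$, which is non-zero and has degree $0$, does not factor through $X_m^d$ in the quotient. There we have $X_{m'}^{d'}\cong T_{m'}$ by induction, and $X_m^d\cong M_m$. So $T_{m'}$ is not a summand of $M_m$.

\emph{Claim 3. $M_m$ has no non-zero summand in $\cQ$.}

Suppose $T\in\cQ$ is indecomposable, and take morphisms $T\to M_m\to T$. By \eqref{ends} the first lifts to $K''[-1]$ and the second factors through $K'$. So the composite factors through the differential $K^{-1}\to K^0$. Since $K$ is minimal, the composite is not invertible.

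\smallskip
Thus $M_m\cong T_m$, and $\ch T_m=\ch X_m^D+\ch K'$. We have $t_m=\ch X_m^D+\sum_{1\leq d<D}\ch Y_m^d$, so Lemma \ref{nocancel} yields
\begin{equation}\label{cut}
\ch T_m=t_m+\sum_{r\geq0}\sum_{n\geq0}(-1)^n\ch C^n(Y_m^{-r})+\sum_{r>0}\sum_{n\geq0}(-1)^n\ch C^{-1-n}(Y_m^r).
\end{equation}
By Lemma \ref{range}(1), $C^{-1-n}(Y_m^r)\cong C^n(Y_m^{-r})$. Finally, $Y_m^{-r}$ is the sum of the objects $Q_i\otimes H(-x-r,x)\Fr[r+2]$ with $2x+r=m-i$, and the formula follows.
\end{proof}

\begin{cory}\label{first}
Suppose $4-2p\leq m\leq2p-2$. Then $Y_m^0=0$, $T_m\cong X_m^0$ and $\ch T_m=t_m$.
\end{cory}

\begin{proof}
By Lemmas \ref{small} and \ref{range}(1), $Y_m^0=0$, while $Y_m^d$ lies in negative degrees for $d<0$ and in non-negative degrees for $d>0$. By Lemma \ref{nocancel}, the complex $K''$ above is then the cone of $X_m^0\to X_m^{-D}$.
\end{proof}

\subsection{Growth}

For $Y\in D(G)$, let $\|Y\|$ be the total number of Weyl factors in the terms of $Y$. This number is subadditive on triangles. Translation multiplies it by at most $6$, and $\|Q_i\otimes Y\Fr\|\leq6\|Y\|$.

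\begin{thm}\label{growth}
There is a constant $c$, independent of $p$, with the following property. Suppose $\xi$ is positive, and let $s=|\xi|/p+2$. Then $T(\xi)$ has at most $s^{c\log s}$ Weyl factors.
\end{thm}

\begin{proof}
Let $\varphi(n)$ be the maximum of $\|H(\xi)\|$ over all $\xi\in\bbz^2$ with $|\xi|\leq n$. Since $T(\xi)$ is a term of $\nabla(\xi)$, it suffices to bound $\varphi$. Fix $n$, and put $N=n/p+3$ and $\psi=\varphi(2n/p+18)$. We claim that
\begin{equation}\label{rec}
\varphi(n)=O(N^3\psi),
\end{equation}
where all implied constants are absolute.

First suppose $\xi$ lies in a wall on which $p\mid y$, and $|\xi|\leq n+2p$. Translating within this wall, we may assume $H(\xi)=\Phi\cV(\zeta)$ with $|\zeta|\leq N$. Pull $\cV(\zeta)$ back to $\hat{\mathcal X}$ and filter it by line bundles. Since $R\pi_*\cO_{\hat{\mathcal X}}=\cO_{\mathcal X}$, we see that $\cV(\zeta)$ is built from at most $N$ shifts of objects $J(\eta)$. Each $\eta$ lies between $\zeta$ and its reflection in $\alpha_2$, so $|\eta|\leq N$.

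For such an $\eta$ the corresponding $m$ has $|m|\leq2N$, so we may take $D=\lceil N\rceil+8$ in the proof of Theorem \ref{main}. The weights appearing in $Y_m^d$ for $|d|\leq D$ have size at most $3D/2\leq2n/p+18$. So $\sum_{|d|\leq D}\|Y_m^d\|=O(N\psi)$. Now \eqref{cut} gives $\|T_m\|=O(N\psi)$, then \eqref{mm} gives $\|X_m^D\|=O(N\psi)$, and \eqref{trunc} gives $\|\Phi J(\eta)\|=O(N\psi)$. Hence $\|H(\xi)\|=O(N^2\psi)$.

The same bound holds for walls on which $p\mid x$, by symmetry, and for vertices, by (H5). Suppose $\xi$ lies in a wall on which $p\mid x+y$, and $|\xi|\leq n+p$. Translation from an end of this wall gives an object built from $H(\xi)$ and one object for each of the other two kinds of wall. So the bound holds here too. Finally, suppose $\xi$ lies in an alcove and $|\xi|\leq n$. Applying (H4) along a shortest gallery from the lowest alcove, we build $H(\xi)$ from shifts of a simple tilting module and of $O(N)$ translates of objects already considered. This proves \eqref{rec}.

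One application of \eqref{rec} replaces $n$ with $O(N)$. Since $2/p\leq2/5$, a further $O(\log N)$ applications bring the argument below $31$, each at the cost of a factor $O(N^3)$. By Bott's theorem $\varphi(31)=1$ for $p\geq31$, so $\varphi(31)$ is bounded independently of $p$. The theorem follows.
\end{proof}

\section{Evaluating the correction terms}\label{eval}

\subsection{A tilting coresolution}

The calculation of $z(x,r)$ rests on one family of minimal complexes.

\begin{propn}\label{cores}
Suppose $1\leq k<p$. Then $\Delta(pk,p-1)$ lies in degrees $0,\dots,k-1$, and its term in degree $d$ is
\[
T_{2k-3d}\ \oplus\bigoplus_{i\equiv d\ (\mathrm{mod}\ 2)}\ \bigoplus_{l\geq1}\ Q_i\otimes T\left(k-d-l,\ \tfrac{d+i}2-l\right)\Fr,
\]
where summands with a non-positive label are omitted.
\end{propn}

\begin{proof}
By (H1) and (H2), $\Delta(pk,p-1)\cong\Phi\cV(-k,k)[2]$. The $P$-module $N_0=\Ind_B^P(-k-1,k-1)$ is a twist of the $(k-1)$th symmetric power of a two-dimensional module. So its lowest $k-t$ weight spaces form a $B$-submodule
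\[
N_t\cong\Ind_B^P(0,k-1-t)\otimes(t-k-1,-t).
\]
Let $R_t$ be the derived image under $\pi$ of the bundle on $\hat{\mathcal X}$ associated with $N_t$. Then $R_0=\cV(-k,k)$ and $R_k=0$, and there are triangles $R_{t+1}\to R_t\to J(t-k,k-2t)\{t\}$.

We have $R_0=(R_0)_{\geq0}$, and we pass from $(R_d)_{\geq d}$ to $(R_{d+1})_{\geq d+1}$ in two steps. The cone of $(R_{d+1})_{\geq d}\to(R_d)_{\geq d}$ is $J(d-k,k-2d)_{\geq0}\{d\}$. By \eqref{comp} and Corollary \ref{first}, the functor $\Phi[2]$ sends this to $T_{2k-3d}[-d]$. The cone of $(R_{d+1})_{\geq d+1}\to(R_{d+1})_{\geq d}$ is sent to the sum of the objects $Q_i\otimes(R_{d+1})_{i,d}\Fr[2-d]$.

It remains to compute $(R_{d+1})_{i,d}$. This vanishes unless $d\leq k-2$ and $d=i+2j$ with $j\geq0$. In that case, writing $c=i+j$, it equals
\[
\RInd_B^G\big(N_{d+1}\otimes(c,j)\big)=\RInd_B^G\big(\Ind_B^P(0,k-2-d)\otimes(c+d-k,-c-1)\big).
\]
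Induce first to $P$. If $c=0$ we get zero, and otherwise we get
\[
\Ind_B^P(0,k-2-d)\otimes\Ind_B^P(d-k,c-1)[-1].
\]
The highest $\SL_2$-weight here is less than $p$, so the Clebsch--Gordan decomposition holds. Therefore
\[
(R_{d+1})_{i,d}\cong\bigoplus_{l=1}^{\min\{c,\,k-d-1\}}H(l+d-k,\ c+k-d-2l)[-1].
\]
By Bott's theorem the $l$th summand is $T(k-d-l,c-l)[-2]$, or zero if $l=c$.

So $\Delta(pk,p-1)$ has a tilting complex with the stated terms. The parity of $d$ is that of $2k-3d$ and of $i$, so adjacent terms have no common summand and the complex is minimal.
\end{proof}

For $k,d\geq1$ put $a=k-d-1$ and $b=\lfloor d/2\rfloor$, and define
\[
\omega_{k,d}=\begin{cases}
\sum_{l\geq0}\big(e(a-l,b-l)+f(a+1-l,b-2-l)+g(a-l,b-l)\big)&(d\text{ even})\\[3pt]
\sum_{l\geq0}\big(e(a-l,b-1-l)+f(a+1-l,b-l)+g(a+1-l,b-l)\big)&(d\text{ odd}).
\end{cases}
\]
This is a multiplicity-free sum of Weyl characters, and is zero if $d\geq k$.

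\begin{cory}\label{syz}
Suppose $1\leq k<p$ and $d\geq1$. Then $\sum_{n\geq0}(-1)^n\ch C^{d+n}(\Delta(pk,p-1))=\omega_{k,d}$.
\end{cory}

\begin{proof}
By Proposition \ref{cores}, Corollary \ref{first} and \eqref{tm}, the term in degree $d$ has character
\[
\sum_{i\equiv d\ (\mathrm{mod}\ 2)}\ \sum_{l\geq1}q_i\left(k-d-l,\tfrac{d+i}2-l\right).
\]
Substituting the definition of $q_i$, we see that this equals $\omega_{k,d}+\omega_{k,d+1}$.
\end{proof}

\subsection{The characters $z(x,r)$}

Now we can give our second main result.

\begin{thm}\label{zval}
Suppose $x\geq1$, $r\geq0$ and $2x+r\leq2p^2$. Write $x=kp+j$ with $0\leq j<p$, and put $\tau=\tau_{(x,r)}$. Then
\[
z(x,r)=\begin{cases}
\chi^+(kp-j,j)&(r=0)\\
\tau\,\omega_{k,r}&(0<r<p,\ j=0)\\
\tau(\omega_{1,r}+\dots+\omega_{k,r})&(0<r<p,\ 0<j<p-r)\\
\tau(\omega_{1,r-1}+\dots+\omega_{k,r-1})&(0<r<p,\ j>p-r)\\
0&(\text{otherwise}).
\end{cases}
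\]
\end{thm}

\begin{proof}
Write $N(x,r)=H(-x-r,x)[2]$, so that $z(x,r)=\sum_{n\geq0}(-1)^n\ch C^{r+n}(N(x,r))$. For $1\leq l\leq p$ and $0<s<p$, (H1) and (H2) give
\begin{equation}\label{walls}
N(lp,s)\cong\Delta(lp,s),\qquad N(lp-s,s)\cong\nabla(lp-s,s),\qquad N(lp,0)=0.
\end{equation}

\emph{The case $r=0$.} If $j=0$ or $k=0$, then $N(x,0)=0$. Otherwise put $\eta=(kp-j,j)$, and translate $H(-kp,kp)=0$ to the orbit of $(-x,x)$. By (H4) the zero object is built from
\[
H(-kp,kp-j)\cong\nabla(\eta)[-2],\qquad H(-x,x),\qquad H(j-kp,kp)\cong\Delta(\eta)[-1],
\]
in this order. So $N(x,0)$ is the cone of a homomorphism $\nabla(\eta)\to\Delta(\eta)$. Now $\Delta(\eta)$ lies in degrees $\geq0$, and $\nabla(\eta)[1]$ in degrees $\leq-1$. The only possible cancellation is between the two copies of $T(\eta)$. It would make the homomorphism non-zero on the highest weight space, and hence an isomorphism. But $H(-x,x)$ has non-zero first cohomology by Andersen's criterion \cite[II.5.15]{J}, because $(-x,x)+kp\alpha_1=\eta$ is positive. So there is no cancellation, and $z(x,0)=\chi(\eta)$.

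\emph{The case $0<r<p$.} Here $k<p$. If $j=0$ or $j=p-r$, the result follows from \eqref{walls} and Corollary \ref{syz}. Otherwise $(x,r)$ lies in an alcove. Let $A_l$ and $B_l$ be the objects $N(x',r')$, where $(x',r')$ is the point of $W_p(x,r)$ in the alcove
\[
\{x'>lp,\ r'>0,\ x'+r'<(l+1)p\}\quad\text{or}\quad\{x'<(l+1)p,\ r'<p,\ x'+r'>(l+1)p\}
\]
respectively. Then $N(x,r)$ is $A_k$ if $j<p-r$, and $B_k$ if $j>p-r$. Let $\Delta_l$ and $\nabla_l$ be the translates of $\Delta(lp,p-1)$ and $\nabla(lp-1,1)$ off their walls to this orbit. By (H4) and \eqref{walls} there are triangles
\begin{equation}\label{ab}
B_l\longrightarrow\nabla_{l+1}\longrightarrow A_l,\qquad B_l\longrightarrow\Delta_{l+1}\longrightarrow A_{l+1}\qquad(0\leq l<p).
\end{equation}
So $A_k$ is built from $A_0,\Delta_1,\dots,\Delta_k$ and the objects $\nabla_l[1]$, which lie in negative degrees. Moreover $A_0$ is a tilting module labelled by a point of the lowest alcove.

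Call an alcove \emph{even} if it is a translate of the lowest alcove, and \emph{odd} otherwise. The terms of even degree in Proposition \ref{cores} have labels in walls on which $p\mid x$ or $p\mid y$, and the alcoves above these walls are even. The terms of odd degree have labels in walls on which $p\mid x+y$, and the alcoves above these are odd. So no cancellation takes place between two non-negative degrees of $A_k$. Corollary \ref{syz} now gives the formula for $j<p-r$. If $j>p-r$, then $r\geq2$, and $B_k$ is built from $A_k[-1]$ and an object in degrees $\leq0$. This gives the remaining formula.

\emph{The case $r\geq p$.} Again $k<p$. Define $B_k$ as above, using any regular orbit. From \eqref{ab} and Proposition \ref{cores} we get $\tp B_k\leq\max\{k,1\}\leq p-1$. Starting from the alcove of $B_k$, move through the strip $kp<x'<(k+1)p$ in the direction of increasing $r'$. We reach an alcove whose closure contains $(x,r)$ after at most $r-p$ crossings: none is needed if $r=p$, one suffices if $r=p+1$, and $2\lceil(r-p)/p\rceil$ suffice in general. By Lemma \ref{range}(2) and (H4), $\tp N(x,r)\leq r-1$. Hence $z(x,r)=0$.
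\end{proof}

\subsection{Results of Achar, Hardesty, Jensen, Lusztig and Williamson}

The first tilting characters for $\SL_3$ beyond those given by (T1) were computed by J.~G.~Jensen \cite{JG}, and Parker \cite{P} revisited these calculations. They reach highest weights of order $p^2$. Riche and Williamson \cite{RW} later expressed all tilting characters in terms of the $p$-canonical basis. This gives an algorithm rather than a closed formula, and it is the source of the data behind \cite{LW}.

Lusztig and Williamson conjecture that the characters along the wall are obtained from those for the quantum group by adding terms indexed by labelled points, which move along the walls and bounce inside the alcoves. L.~T.~Jensen \cite{JT} found by further computation that the rules need to be corrected, and proposed a new version. Our formula explains this picture. A summand $\chi(\eta)$ of $z(x,r)$ plays the role of a point $\eta$ at time $2x+r$, carrying the $r$th power of the Hecke parameter. The bouncing is the motion of the orbit $W_p(x,r)$ as $x$ increases. We have not carried out a term-by-term comparison with either set of rules, and Theorems \ref{main} and \ref{zval} determine the characters independently of them. In particular, the exponential growth deduced in \cite{LW} from the original rules is ruled out by Theorem \ref{growth}.

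The closest precedent for our method is the work of Achar and Hardesty \cite{AH}. They interpret tilting modules as silting complexes of coherent sheaves, and glue these along nilpotent orbits in order to study support varieties. The truncation in the proof of Theorem \ref{main} is a gluing of this kind, in the sense of Bondarko's weight structures \cite{B}. Minimal tilting complexes are studied systematically by Gruber \cite{G}. The non-vanishing of $H(-x,x)$, which produces the first correction terms, goes back to an example of Mumford and to work of Griffith and Andersen (see \cite[II.5]{J}).

\section{Decomposition numbers for three-part partitions}\label{sym}

Let $S^\lambda$ and $D^\mu$ be the Specht modules and simple modules for $\bbf\mathfrak S_n$, in James's labelling. Suppose $\lambda$ has at most three parts. If $D^\mu$ is a composition factor of $S^\lambda$, then $\mu$ dominates $\lambda$, and so has at most three parts too. Write $\bar\lambda=(\lambda_1-\lambda_2+1,\lambda_2-\lambda_3+1)$. By \cite{D,E}, for partitions $\lambda,\mu$ of $n$ with at most three parts,
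\begin{equation}\label{de}
[S^\lambda:D^\mu]\text{ is the coefficient of }\chi(\bar\lambda)\text{ in }\ch T(\bar\mu).
\end{equation}
Our results now take the following form.

\begin{thm}\label{final}
Suppose $p\geq5$, and $\lambda,\mu$ are partitions of $n$ with at most three parts.
\begin{enumerate}
\item If $n\leq p^3$, then $[S^\lambda:D^\mu]$ is given by \eqref{de}, (T1), (T2) and the formula
\[
\ch T_m=t_m+\sum_{i=0}^2\ \sum_{\substack{x\geq1,\ 0\leq r<p\\2x+r=m-i}}\ \sum_{u,v\geq1}c_r\,z_{u,v}(x,r)\,q_i(u,v)\qquad(1\leq m\leq2p^2),
\]
where $z_{u,v}(x,r)$ is the coefficient of $\chi(u,v)$ in the sum given in Theorem \ref{zval}.
\item For any $n$, if $\mu$ has $p$-weight $w$, then
\[
[S^\lambda:D^\mu]\leq(w+2)^{C\log(w+2)},
\]
where $C$ is an absolute constant.
\end{enumerate}
\end{thm}

\begin{proof}
We have $|\bar\mu|\leq n+2$, so for $n\leq p^3$ the reductions (T1) and (T2) only involve $T_m$ with $1\leq m\leq2p^2$. For these $m$ the summands with $x\leq0$ in Theorem \ref{main} vanish by Lemma \ref{small}, and (1) follows from Theorem \ref{zval}. For (2), the $p$-core of $\mu$ is $p$-restricted with at most three parts, so has size at most $6(p-1)$. Hence $|\bar\mu|/p\leq w+6$, and we apply Theorem \ref{growth}.
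\end{proof}

\begin{eg}
Take $p=5$ and $\mu=(53)$, so that $D^\mu$ is the trivial module and $T(\bar\mu)=T_{21}$. The only non-zero correction term has $i=0$ and $(x,r)=(10,1)$, and
\[
z(10,1)=\tau_{(10,1)}\,\omega_{2,1}=\tau_{(10,1)}\chi(4,1)=\chi(1,4).
\]
Hence
\[
\ch T_{21}=t_{21}+2q_0(1,4)=\chi(54,1)+\chi(46,5)+\chi(45,4)+2\chi(5,24)+2\chi(9,16)+2\chi(1,20).
\]
So the trivial $\bbf\mathfrak S_{53}$-module occurs once in each of $S^{(53)}$, $S^{(49,4)}$ and $S^{(48,4,1)}$, twice in each of $S^{(28,24,1)}$, $S^{(28,20,5)}$ and $S^{(24,24,5)}$, and in no other Specht module labelled by a partition with at most three parts.
\end{eg}

\end{document}
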